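\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Con}[equation]{Construction}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Rem}[equation]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
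\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\infl}{infl}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\iHom}{\mathcal{H}\mathrm{om}}
\newcommand{\Loco}[1]{\Loc_\otimes\langle #1\rangle}
\newcommand{\Thickt}[1]{\Thick_\otimes\langle #1\rangle}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Sn}{\mathbb{S}_{\le n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\hG}{\widehat{\mathbb{G}}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\unit}{\mathbf{1}}
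\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}

\begin{document}

\title[Spherical stratification]{Stratifying spherical representations\\ of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry Barthel's classification of the localizing tensor ideals in the stable module category of a finite group $G$ from the integers to the sphere spectrum. Over any truncated connective ring spectrum with Noetherian $\pi_0$, the ideals are still parametrized by subsets of the cohomological variety of $G$. Over the sphere, an ideal amounts to one localizing subcategory of $p$-local spectra for each prime $p$ and each conjugacy class of non-trivial $p$-subgroups. We prove this more generally for flat algebras over the sphere with regular reductions of finite dimension, and also for colocalizing coideals. Permutation modules do not generate in this setting. We replace generation by a descent theorem, which rests on a relation between Steenrod operations and differential operators in characteristic $p$.
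\end{abstract}

\subjclass[2020]{18G65, 18G80, 20C12, 55P43, 55P91, 55S10}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns representations of a finite group $G$ over a commutative ring spectrum $R$. Following A.~Krause \cite{Kra} and Barthel \cite{Bar21}, put
\[
\rep(G,R)=\Fun(BG,\Perf(R)),\qquad \Rep(G,R)=\Ind\rep(G,R),
\]
and let the stable module category $\StMod(G,R)$ be the localization of $\Rep(G,R)$ away from $R[G]$.

For a Dedekind domain $R$ of characteristic $0$, Barthel \cite{Bar21} proved that the localizing tensor ideals of $\StMod(G,R)$ correspond to the subsets of $\Spec^h(H^*(G;R))\setminus\Spec(R)$. His proof builds on the theorem of Benson, Iyengar, and Krause over fields \cite{BIK} and on Lau's computation of the Balmer spectrum \cite{Lau}. The result was extended to regular rings in \cite{Bar22,BIKP}, and then to all Noetherian rings, and to finite flat group schemes, in \cite{BBIKP}; see also \cite{Gom}. All these coefficient rings are discrete. But $\Z$ is only the first stage of the Postnikov tower $\Sn=\tau_{\le n}\bS$ of the initial ring spectrum. We solve the classification problem for the whole tower and for its limit.

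\begin{Thm*}
Let $G$ be a finite group.
\begin{enumerate}
\item For $0\le n<\infty$, the localizing tensor ideals of $\StMod(G,\Sn)$ correspond bijectively to the subsets of $\Spec^h(H^*(G;\Z))\setminus\Spec(\Z)$.
\item The localizing tensor ideals of $\StMod(G,\bS)$ correspond bijectively to the families $(\cZ_P)$ which assign, for every prime $p$, a localizing subcategory $\cZ_P\subseteq\Sp_{(p)}$ to each conjugacy class of non-trivial $p$-subgroups $P\le G$.
\end{enumerate}
\end{Thm*}

The case $n=0$ is Barthel's theorem for $\Z$. In the limit, each Quillen stratum of the cohomological variety is replaced by one copy of $p$-local stable homotopy theory. A further copy appears for each $p$-subgroup that is not elementary abelian.

\subsection{Overview of results}

Part (a) is a special case of the following extension of the main theorem of \cite{Bar21}. It is a short deduction from \cite{BBIKP}.

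\begin{thmx}\label{thm:a}
Let $R$ be connective, with $\pi_0R$ Noetherian and $\pi_iR=0$ for $i\gg0$. Then $\Rep(G,R)$ is stratified over $\Spec^h(H^*(G;\pi_0R))$, and $\StMod(G,R)$ is stratified over the complement of $\Spec(\pi_0R)$.
\end{thmx}

Most of the paper is devoted to part (b). For a subgroup $P\le G$ of prime power order, put $R_P=R^\wedge_p$ if $P$ is a non-trivial $p$-group, and $R_P=R$ if $P=1$. The proper Tate construction $X\mapsto X^{\tau P}$ on $\rep(P,R)$ extends to a colimit preserving functor $\Phi^P\colon\Rep(P,R)\to\Mod(R_P)$. We define the \emph{support of $Y\in\Rep(G,R)$ at $P$} to be the localizing subcategory
\[
\Supp_P(Y)=\Loc\langle\,\Phi^P(X\otimes\res_PY)\mid X\in\rep(P,R)\,\rangle\subseteq\Mod(R_P).
\]

\begin{thmx}\label{thm:b}
Let $R$ be connective. Assume that, for each prime $p$ dividing $|G|$, the ring spectrum $R\otimes_{\bS}\Fp$ is a discrete regular Noetherian ring of finite Krull dimension, possibly zero. Then support induces a bijection
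\[
\begin{Bmatrix}\text{Localizing tensor}\\ \text{ideals of }\Rep(G,R)\end{Bmatrix}
\xrightarrow{\ \sim\ }
\prod_{(P)}\begin{Bmatrix}\text{Localizing subcategories}\\ \text{of }\Mod(R_P)\end{Bmatrix},
\]
where $(P)$ runs through the conjugacy classes of subgroups of prime power order, including $P=1$. There is a parallel bijection between colocalizing coideals and families of colocalizing subcategories. Both statements hold for $\StMod(G,R)$ once the factor $P=1$ is omitted.
\end{thmx}

The hypothesis holds for $\bS$ and its arithmetic localizations and completions, for $\bS[t_1,\dots,t_m]$, and for the spherical Witt vectors of a perfect field. It also holds for the \'etale $\bS$-algebra lifting a ring of algebraic integers with its discriminant inverted.

Let $\Perm(G,R)\subseteq\Rep(G,R)$ be the localizing subcategory generated by the permutation modules $R[G/H]$. This is the category of modules over the Borel $G$-spectrum of $R$. By a theorem of Mathew \cite[Thm.~A.4]{Tre}, it is all of $\Rep(G,R)$ when $R$ is a discrete regular ring. Over the sphere this fails badly: the permutation modules generate just one of uncountably many blocks of $\StMod(C_p,\bS)$, see Remark~\ref{rem:cp}. However, the remaining objects create no new ideals.

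\begin{thmx}\label{thm:c}
Let $R$ be as in Theorem~\ref{thm:a} or Theorem~\ref{thm:b}. The inclusion $\Perm(G,R)\subseteq\Rep(G,R)$ induces bijections on localizing tensor ideals and on smashing ideals.
\end{thmx}

The closest earlier results with spectral coefficients concern categories generated by orbits, namely genuine $G$-spectra \cite{BS}, spectral Mackey functors \cite{BHS}, and modules over Borel Lubin--Tate theory \cite{BCHNP}. The Segal conjecture \cite{Car84} describes $\Perm(G,\bS)$ as a completion of genuine $G$-spectra, and so it predicts the answer in Theorem~\ref{thm:b}. It does not describe the other objects of $\Rep(G,\bS)$, and our proof does not use it.

\subsection{Overview of methods}

Isotropy separation reduces Theorem~\ref{thm:b} to a $p$-group $G$, a $p$-complete ring $R$, and the localization of $\Rep(G,R)$ away from all proper subgroups. Write $\epsilon_G$ for the unit of this localization. We regard objects of $\Rep(G,R)$ as exact functors on $\rep(G,R)$. A central subgroup $C$ of order $p$ then gives a commutative algebra $A_C\colon X\mapsto (X^{tC})^{hG/C}$. The induction on $|G|$ is driven by the next result, which combines Proposition~\ref{prop:blocks} and Theorem~\ref{thm:descent}.

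\begin{thmx}\label{thm:d}
The category of $A_C$-modules in $\Rep(G,R)$ is a product of copies of $\Rep(G/C,R)$ indexed by $\Z_p/\Z$. Moreover, $\epsilon_G$ lies in the localizing tensor ideal generated by $A_C$.
\end{thmx}

The second assertion is the main point. To prove it, we lift points of the cohomological variety of an elementary abelian group $E$ of rank $r$ to the sphere. The lifts play a role similar to that of $\pi$-points \cite{FP}. Let $\Omega\subseteq\mathbb{P}^{r-1}_{\Fp}$ be the complement of the rational hyperplanes.

\begin{thmx}\label{thm:e}
Let $B$ be a $p$-complete $R$-algebra satisfying the hypothesis of Theorem~\ref{thm:b} at $p$. Every $z\in\Omega(B\otimes_{\bS}\Fp)$ defines an exact lax symmetric monoidal functor $\omega_z\colon\rep(E,R)\to\Perf(B)$ with $\omega_z(R)\simeq B$. Its formation commutes with flat base change in $B$.
\end{thmx}

This is Theorem~\ref{thm:points}. Its algebraic source is the following fact. Over the localized cohomology of $E$, an action of the Steenrod algebra is the same thing as an action of all differential operators together with a commuting linear action of a second Steenrod algebra.

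The functors $\omega_z$ are constant along formal neighborhoods in $\Omega$. A faithfully flat extension therefore moves the universal point into a punctured formal neighborhood of the boundary point defined by $C$. There the associated algebra receives a map from $A_C$, and this leads to Theorem~\ref{thm:d}.

Several ingredients are borrowed. The polynomial $f_\phi$ of Section~\ref{sec:steenrod} has the Dickson--M\`ui invariants as its coefficients, and it underlies the Singer construction used in \cite{AGM}. The untwisted rank one case of Proposition~\ref{prop:ext} is a dual form of the calculations of Lin, Davis, Mahowald, and Adams \cite{LDMA} and of Gunawardena. Our use of differential operators and of limits along Frobenius follows the theory of stratified bundles \cite{Gie,Ogu}. The formal descent arguments are variants of those in \cite{Mat,BCHNPS}.

\subsection{Conventions and terminology}

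We work with $\infty$-categories, and ring spectra are $\mathbb{E}_\infty$ unless they are endomorphism rings. A \emph{big tt-category} is a rigidly-compactly generated symmetric monoidal stable $\infty$-category. A \emph{geometric functor} $f^*$ is a colimit preserving symmetric monoidal functor between such categories. It has adjoints $f^*\dashv f_*\dashv f^!$ and satisfies the projection formula. The word \emph{stratified} has its meaning from \cite{BHS,Bar21}. Tensor products with a spectrum such as $\Sn$ or $\Fp$ are taken over $\bS$. We do not assume that localizing subcategories form a set; our bijections are given by mutually inverse constructions.

\section{Relative stratification and descent}

The localizing subcategories of spectra are not classified, so we need a relative form of minimality. This section introduces it and establishes two permanence properties.

\begin{Not}
A \emph{colocalizing coideal} of a big tt-category is a full stable subcategory closed under limits and under all the functors $\iHom(X,-)$. A localizing subcategory is an ideal, and a colocalizing subcategory is a coideal, as soon as it is closed under tensoring with compact objects. We write $Y\sim Y'$ if $Y$ and $Y'$ generate the same localizing ideal, and $Y\approx Y'$ if they generate the same colocalizing coideal. For a geometric functor, $f^*$ preserves $\sim$ and $f^!$ preserves $\approx$.
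\end{Not}

\begin{Lem}\label{lem:detect}
Let $f^*\colon\cS\to\cT$ be geometric, with $\unit\in\Loco{f_*\unit}$. Then $f^*Y\sim f^*Y'$ implies $Y\sim Y'$, and $f^!Y\approx f^!Y'$ implies $Y\approx Y'$.
\end{Lem}
\begin{proof}
Let $\cL=\Loco{Y'}$. The objects $W$ with $f_*(V\otimes W)\in\cL$ for all $V\in\cT$ form a localizing ideal. It contains $f^*Y'$ by the projection formula, so it contains $f^*Y$. Hence $f_*\unit\otimes Y\in\cL$. The objects $X$ with $X\otimes Y\in\cL$ form a localizing ideal, which therefore contains $\unit$. Thus $Y\in\cL$, and the first claim follows by symmetry. For the second, replace $\otimes$ by $\iHom$ and use $f_*\iHom(V,f^!Y')\simeq\iHom(f_*V,Y')$.
\end{proof}

\begin{Def}
Let $\iota^*\colon\Mod(R)\to\cT$ be geometric. We call $\cT$ \emph{minimal over $R$} if the following hold:
\begin{enumerate}
\item The map $R\to\iota_*\unit$ has an $R$-linear retraction.
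\item For each $Y\in\cT$ there are $R$-modules $Z,Z'$ with $Y\sim\iota^*Z$ and $Y\approx\iota^!Z'$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{prop:minimal}
Suppose that $\cT$ is minimal over $R$. For $\cZ\subseteq\Mod(R)$, put
\[
\widetilde{\cZ}=\{\,Y\in\cT\mid\iota_*(X\otimes Y)\in\cZ\text{ for all compact }X\,\}.
\]
Then $\cZ\mapsto\widetilde{\cZ}$ is a bijection from localizing subcategories to localizing ideals, with inverse $(\iota^*)^{-1}$. It is also a bijection from colocalizing subcategories to colocalizing coideals, with inverse $(\iota^!)^{-1}$.
\end{Prop}
\begin{proof}
If $\cZ$ is localizing, then $\widetilde{\cZ}$ is a localizing ideal. The formula $\iota_*(X\otimes\iota^*Z)\simeq\iota_*X\otimes_RZ$ and condition (a) show that $\iota^*Z\in\widetilde{\cZ}$ if and only if $Z\in\cZ$. By condition (b), a localizing ideal is determined by its preimage under $\iota^*$. The second statement follows in the same way from $\iota_*(X\otimes\iota^!Z)\simeq\Hom_R(\iota_*(X^\vee),Z)$.
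\end{proof}

\begin{Prop}\label{prop:permanence}
Let $f^*\colon\cS\to\cT$ be a geometric functor under $\Mod(R)$.
\begin{enumerate}
\item If $\unit\in\Loco{f_*\unit}$ and $\cT$ is minimal over $R$, then so is $\cS$.
\item Suppose that there are invertible objects $S_a\in\cT$, with $S_0=\unit$, such that
\[
\textstyle\prod_a\cS\to\cT,\qquad (Y_a)\mapsto\bigoplus_aS_a\otimes f^*Y_a,
\]
is an equivalence. If $\cS$ is minimal over $R$, then so is $\cT$.
\end{enumerate}
\end{Prop}
\begin{proof}
In (a), the retraction is the composite $\End_{\cS}(\unit)\to\End_{\cT}(\unit)\to R$, and the second condition follows from Lemma~\ref{lem:detect}.

In (b), the functor $f_*$ is the projection to a factor. So $f^*$ is fully faithful and $f^!\simeq f^*$. Moreover, the displayed sum $Y$ is also a product. Hence $Y\sim f^*(\bigoplus_aY_a)$ and $Y\approx f^!(\prod_aY_a)$, and we apply minimality of $\cS$.
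\end{proof}

\section{The stable module category of a ring spectrum}

Here we set up the functor model for $\Rep(G,R)$ and separate this category into one stratum for each subgroup. We then treat truncated coefficients. Throughout, $G$ is a finite group and $R$ is connective.

\subsection{Representations as functors}

\begin{Rec}
Since $\rep(G,R)$ is rigid, sending $Y$ to $X\mapsto\Hom(\unit,X\otimes Y)$ identifies $\Rep(G,R)$ with the category of exact functors $\rep(G,R)\to\Sp$. Limits and colimits are computed pointwise. The tensor product is Day convolution, so commutative algebras are exact lax symmetric monoidal functors. Restriction to $H\le G$ has a two-sided adjoint, given by $(\ind_H^GY)(X)=Y(\res_HX)$.

An $R$-module $M$ defines an object $bM\colon X\mapsto(X\otimes_RM)^{hG}$. The functor $b$ is exact and lax symmetric monoidal, it preserves limits, and $bR=\unit$.

There is a geometric functor $\Sp_G\to\Rep(G,R)$ from genuine $G$-spectra, which takes a finite $G$-spectrum $Z$ to $R\otimes Z$. We suppress it from the notation. Write $\underline{Y}$ for the Borel $G$-spectrum of a spectrum $Y$ with $G$-action, and $Y^{\tau H}$ for the geometric $H$-fixed points of $\underline{Y}$. For $Z\in\Sp_G$ we have
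\begin{equation}\label{eq:borel}
(Z\otimes bM)(X)\simeq\big(Z\otimes\underline{X\otimes_RM}\big)^G,
\end{equation}
because the two sides agree for finite $Z$ and preserve colimits in $Z$.
\end{Rec}

\subsection{The strata}

Let $\epsilon_G=\widetilde{E}\mathcal{P}$, where $\mathcal{P}$ is the family of proper subgroups of $G$. Let $\Rep^\Phi(G,R)$ be the category of modules over this idempotent algebra in $\Rep(G,R)$. Its unit has endomorphism ring $R^{\tau G}$. For $H\le G$ we obtain a geometric functor
\[
\varphi_H^*=\epsilon_H\otimes\res_H(-)\colon\Rep(G,R)\to\Rep^\Phi(H,R),
\]
with adjoints $\varphi_{H*}=\ind_H^G$ and $\varphi_H^!=\iHom(\epsilon_H,\res_H-)$.

\begin{Lem}\label{lem:strata}
Let $H,K\le G$ and $Y\in\Rep^\Phi(H,R)$.
\begin{enumerate}
\item The unit of $\Rep(G,R)$ lies in $\Loc\langle\varphi_{H'*}\unit\mid H'\le G\rangle$.
\item Both $\varphi_K^*\varphi_{H*}Y$ and $\varphi_K^!\varphi_{H*}Y$ vanish unless $K$ is conjugate to $H$. For $K=H$, both are the sum of the conjugates ${}^gY$ over $g\in N_G(H)/H$.
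\item If $|H|$ is divisible by two different primes, then $\Rep^\Phi(H,R)=0$.
\item If $H$ is a non-trivial $p$-group, then base change is an equivalence $\StMod(H,R)\simeq\StMod(H,R^\wedge_p)$. Hence $\Rep^\Phi(H,R)\simeq\Rep^\Phi(H,R^\wedge_p)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The fiber of $G/H'_+\to\ind_{H'}^G\epsilon_{H'}$ is built from orbits with smaller stabilizers. By induction, every orbit lies in the given subcategory.

(b) Apply the double coset formula. The restrictions of $Y$ to proper subgroups vanish. Objects induced from proper subgroups of $K$ are killed by $\epsilon_K\otimes-$ and by $\iHom(\epsilon_K,-)$.

(c) Some integral combination of the $H$-sets $H/H_p$, with $H_p$ a Sylow $p$-subgroup, has cardinality $1$. Its image in $\pi_0\bS^{hH}$ is a unit and a sum of proper transfers. So $\bS^{\tau H}=0$.

(d) For $R=\Z$, compare \cite[Prop.~5.2]{Kra}. Mapping spectra between objects of $\rep(H,R)$ in the stable module category are Tate constructions \cite[Lem.~4.2]{Kra}. The functor $(-)^{tH}$ kills spectra on which $p$ is invertible, so base change is fully faithful.

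Let $F$ be the cofiber of $|H|-\sum_{h\in H}h$ acting on $\bS[H]$. It is compact in $\Fun(BH,\Sp)$, and $F[1/p]\simeq(\bS\oplus\Sigma\bS)[1/p]$. Hence there is a map $F\to\bS\oplus\Sigma\bS$ whose cofiber $T$ is a finite $p$-power torsion spectrum with $H$-action. Any $X\in\rep(H,R^\wedge_p)$ is stably a retract of $X\otimes T$. Since $R\otimes T\simeq R^\wedge_p\otimes T$, the object $X\otimes T$ is perfect over $R$ and is its own base change. This proves essential surjectivity.
\end{proof}

In particular, for $P$ of prime power order there is a geometric functor $\iota^*\colon\Mod(R_P)\to\Rep^\Phi(P,R)$. The functor $\Phi^P$ of the introduction is $\iota_*(\epsilon_P\otimes-)$.

\subsection{Truncated coefficients}

\begin{Lem}\label{lem:lift}
Suppose that $\pi_iR=0$ for $i\gg0$. For every $\alpha\in H^{2j}(G;\pi_0R)$, some power $\alpha^{|G|^m}$ lifts to $\pi_*R^{hG}$.
\end{Lem}
\begin{proof}
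The homotopy fixed point spectral sequence is multiplicative and has finitely many rows. The targets of its differentials are killed by $|G|$. If $\alpha$ survives to the $E_s$-page, then $d_s(\alpha^{|G|})=|G|\alpha^{|G|-1}d_s\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
Put $k=\pi_0R$. By the main theorem of \cite{BBIKP}, the category $\Rep(G,k)$ is stratified, with Balmer spectrum $\Spec^h(H^*(G;k))$. Let $f^*\colon\Rep(G,R)\to\Rep(G,k)$ be base change, so that $f_*\unit=bk$.

The unit $bR$ is a finite extension of shifts of the $bk$-modules $b(\pi_iR)$. Thus $\unit\in\Thickt{f_*\unit}$. It follows that $f^*$ is conservative and detects tensor nilpotence of maps, so $\Spc(f^*)$ is surjective by \cite[Thm.~1.3]{Bal}. By Lemma~\ref{lem:lift}, every closed subset of $\Spec^h(H^*(G;k))$ is the support of $f^*K$ for a Koszul object $K\in\Thick\langle\unit\rangle$. Hence $\Spc(f^*)$ is also a topological embedding, so it is a homeomorphism.

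Geometric functors preserve the idempotents attached to Thomason subsets \cite[Thm.~6.3]{BF}. Being conservative, $f^*$ therefore preserves supports. By Lemma~\ref{lem:detect}, two objects of $\Rep(G,R)$ with the same support generate the same localizing ideal. This is stratification. The statement for $\StMod(G,R)$ follows on removing the support of $R[G]$, which is $\Spec(k)$.
\end{proof}

\section{Steenrod modules and differential operators}\label{sec:steenrod}

This section is purely algebraic. We decompose Steenrod operations over the localized cohomology of an elementary abelian group, and use the decomposition to describe completions at a point.

\begin{Not}\label{not:lambda}
Let $E$ be an elementary abelian $p$-group of rank $r\ge1$, and let $\cA$ be the mod $p$ Steenrod algebra. For $p$ odd and $\lambda\in\Hom(E,\Fp)$, let $x_\lambda\in H^1(E;\Fp)$ be the corresponding class and put $y_\lambda=\beta x_\lambda$. For $p=2$, call the corresponding class $y_\lambda$, and delete all the variables $x$, $\mathsf{x}$, and $\tau$ below. Put
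\[
\Lambda=H^*(E;\Fp)[\,y_\lambda^{-1}\mid\lambda\ne0\,].
\]
Choose a basis $\lambda_1,\dots,\lambda_r$. Set $x_i=x_{\lambda_i}$ and $y=y_{\lambda_1}$, and set $h_i=y_{\lambda_i}/y$ for $2\le i\le r$. Let $\delta(h)$ be the product of the non-zero forms $c_1+\sum_{i\ge2}c_ih_i$ with $c_i\in\Fp$. Then
\[
\Lambda_\circ=\Fp[h_2,\dots,h_r][\delta(h)^{-1}]
\]
is the coordinate ring of $\Omega$. It does not depend on the basis, and $\Lambda$ is the exterior algebra on $x_1,\dots,x_r$ over $\Lambda_\circ[y^{\pm1}]$.

The action of $\cA$ extends uniquely to $\Lambda$. A \emph{Steenrod module} is a graded $\Lambda$-module with an $\cA$-action satisfying the Cartan formula; no instability condition is imposed. A graded module is \emph{bounded} if it is non-zero in only finitely many degrees.
\end{Not}

\subsection{A product decomposition}

\begin{Rec}
For a graded commutative $\Fp$-algebra $T$, let $\bG(T)$ be the group of degree preserving formal substitutions
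\[
g(\mathsf{y},\mathsf{x})=\Big(\mathsf{y}+\sum_{i\ge1}\xi_i\mathsf{y}^{p^i},\ \mathsf{x}+\sum_{i\ge0}\tau_i\mathsf{y}^{p^i}\Big),\qquad\xi_i,\tau_i\in T,
\]
where $\mathsf{y},\mathsf{x}$ have the degrees of $y_\lambda,x_\lambda$. By \cite{Mil}, the group $\bG$ is represented by the dual Steenrod algebra. Let $\hG(T)$ be the subgroup on which all the coefficients $\xi_i,\tau_i$ are nilpotent and almost all are zero. It consists of the maps from the dual Steenrod algebra that vanish in high degrees. So the representations of $\hG$ are the graded $\cA$-modules. On a bounded $\cA$-module, the action extends to $\bG$.

Let $U(T)$ be the set of graded ring maps $\phi\colon\Lambda\to T$. We view $\phi$ as the additive map $\lambda\mapsto(\phi y_\lambda,\phi x_\lambda)$. Then $\hG$ acts on $U$ by composition, and Steenrod modules are the $\Lambda$-modules equivariant for the action groupoid $\hG\ltimes U$.

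There is a second groupoid on $U$. Write $\phi\equiv\phi'$ if $\phi-\phi'$ has nilpotent coordinates. Equivalently, for some $m$ the two maps agree on the subring $\Lambda^{(m)}$ generated by the elements $y_\lambda^{\pm p^m}$. The ring $\Lambda$ is finite free over $\Lambda^{(m)}$. Hence the modules equivariant for the equivalence relation $\equiv$ are the graded modules over
\[
\cD=\bigcup_m\cD_m,\qquad\cD_m=\End_{\Lambda^{(m)}}(\Lambda).
\]
This is the ring of differential operators. It is generated over $\Lambda$ by the divided partial derivatives $\partial_y^{[j]}$ and $\partial_{h_i}^{[j]}$ and by the odd derivatives $\partial_{x_i}$.
\end{Rec}

For $\phi\in U(T)$, define a polynomial element of $\bG(T)$ by
\[
f_\phi(\mathsf{y},\mathsf{x})=\Big(\mathsf{y}\prod_{\lambda\ne0}\big(1-\mathsf{y}/\phi y_\lambda\big),\ \mathsf{x}+\sum_{i=0}^{r-1}c_i\mathsf{y}^{p^i}\Big),
\]
where the $c_i$ are determined by the condition $f_\phi\circ\phi=0$. This linear system has a unique solution. Indeed, the Moore determinant $\det(y_{\lambda_j}^{p^i})$ is, up to sign, a product of classes $y_\lambda$ with $\lambda\ne0$.

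\begin{Lem}\label{lem:groupoid}
Let $\phi\in U(T)$. For $g\in\hG(T)$ put $g'=f_{g\phi}\,g\,f_\phi^{-1}$. Then $g\mapsto(g\phi,g')$ is a bijection
\[
\hG(T)\xrightarrow{\ \sim\ }\{\phi'\in U(T)\mid\phi'\equiv\phi\}\times\hG(T).
\]
\end{Lem}
\begin{proof}
Let $f_1$ be the first component of $f_\phi$. It is an additive polynomial of degree $p^r$ whose leading coefficient is a unit. So any additive polynomial has the form $k\circ f_1+k_0$, with $k$ and $k_0$ additive and $\deg k_0<p^r$. If the polynomial vanishes at all the $\phi y_\lambda$, then $k_0=0$ by the Moore determinant. Apply this to both components of $f_{g\phi}g-f_\phi$. We find that $g'$ is a polynomial. It is the identity modulo nilpotents, so $g'\in\hG(T)$.

Conversely, a pair $(\phi',g')$ can only come from $g=f_{\phi'}^{-1}g'f_\phi\in\bG(T)$. The additive polynomial map $\eta=g'f_\phi-f_{\phi'}$ has nilpotent coefficients. Hence $g=\id+f_{\phi'}^{-1}\circ\eta$ lies in $\hG(T)$. Evaluating the identity $f_{\phi'}g=g'f_\phi$ on $\phi$ gives $f_{\phi'}(g\phi-\phi')=0$. Now $g\phi-\phi'$ has nilpotent coordinates, and $f_{\phi'}$ is injective on such points. So $g\phi=\phi'$.
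\end{proof}

Write $\cA'$ for a second copy of $\cA$. An $\cA$-module $L$ gives a Steenrod module $\Lambda\otimes L$, with the diagonal action. It also gives a $\cD\otimes\cA'$-module $\Lambda\boxtimes L$, on which $\cD$ acts through $\Lambda$ and $\cA'$ acts through $L$.

\begin{Prop}\label{prop:product}
The category of Steenrod modules is isomorphic to the category of graded $\cD\otimes\cA'$-modules. The isomorphism preserves underlying $\Lambda$-modules and tensor products over $\Lambda$. For bounded $L$ there is a natural isomorphism $\Lambda\otimes L\cong\Lambda\boxtimes L$, which is the identity if $\cA$ acts trivially on $L$.
\end{Prop}
\begin{proof}
The bijections of Lemma~\ref{lem:groupoid} are natural in $T$ and respect composition. They identify $\hG\ltimes U$ with the product of the groupoid $\equiv$ and the group $\hG$, by an isomorphism which is the identity on objects. This gives the first two claims.

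The modules $\Lambda\otimes L$ and $\Lambda\boxtimes L$ are the pullbacks of $L$ along $(g,\phi)\mapsto g$ and $(g,\phi)\mapsto g'$. If $L$ is bounded, then $f_\phi\in\bG(T)$ acts on $T\otimes L$. It intertwines the two structures because $g'f_\phi=f_{g\phi}g$.
\end{proof}

\subsection{Completion at a point}

For $a\in\Z_p$, let $\Lambda(a)$ be the Steenrod module which is free on a class $u_a$ of degree $0$, with $gu_a=(g(y)/y)^au_a$. This factor depends only on the pair $(\phi,g\phi)$. So $\cA'$ acts trivially on $\Lambda(a)$, and $\cD$ acts on $u_a$ as it would on $y^a$.

Let $k$ be a Noetherian $\Fp$-algebra with trivial $\cA$-action, and let $z=(z_2,\dots,z_r)\in\Omega(k)$. Put $s_i=h_i-z_i\in k\otimes\Lambda$. A hat denotes degreewise completion at $(s_2,\dots,s_r)$, and $\hL(a)$ denotes the completion of $k\otimes\Lambda(a)$. Thus $\hL=\hL(0)$ is the exterior algebra on the $x_i$ over $k[[s]][y^{\pm1}]$. Every Steenrod operation and every differential operator commutes with a power of each $s_i$, so it acts continuously. Fix a set $\Xi\subseteq\Z_p$ of representatives for $\Z_p/\Z$ with $0\in\Xi$.

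\begin{Prop}\label{prop:structure}
Let $M$ be a finitely generated graded $k\otimes\Lambda$-module with a $k$-linear Steenrod module structure. Then there is a $\hL$-linear isomorphism of Steenrod modules
\begin{equation}\label{eq:decomposition}
\hM\cong\bigoplus_{a\in\Xi}\hL(a)\otimes_kM_a,
\end{equation}
where the $M_a$ are graded $k\otimes\cA$-modules and $\bigoplus_aM_a$ is finitely generated over $k$.
\end{Prop}
\begin{proof}
View $\hM$ as a $\cD\otimes\cA'$-module. Let $M^\flat\subseteq\hM$ be the common kernel of the $\partial_{x_i}$ and of the $\partial_{h_i}^{[j]}$ with $j>0$. The product of the commuting projectors $\sum_j(-s_i)^j\partial_{h_i}^{[j]}$ and $1-x_i\partial_{x_i}$ identifies $M/(s,x)M$ with $M^\flat$. Taylor expansion then gives
\[
\hM\cong\hL\otimes_{k[y^{\pm1}]}M^\flat.
\]
In particular, $M^\flat$ is finitely generated over $k[y^{\pm1}]$.

The operators $y^j\partial_y^{[j]}$ have degree $0$ and preserve $M^\flat$. They span a copy of the algebra of locally constant functions $\Z_p\to\Fp$, in which they correspond to the binomial coefficients. This algebra acts on a Noetherian $k$-module through a finite quotient, since otherwise infinitely many orthogonal idempotents would act non-trivially. So $M^\flat$ is the direct sum of the eigenspaces
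\[
M_a=\Big\{m\in M^\flat\ \Big|\ y^j\partial_y^{[j]}m=\tbinom{a}{j}m\text{ for all }j\Big\},\qquad a\in\Z_p.
\]
These are $\cA'$-submodules, and $yM_a=M_{a+1}$. Hence $M^\flat=\bigoplus_{a\in\Xi}k[y^{\pm1}]\otimes_kM_a$, and $\bigoplus_{a\in\Xi}M_a$ is finitely generated over $k$.

We conclude that $\hM\cong\bigoplus_{a\in\Xi}\hL(a)\otimes_{k\otimes\Lambda}(\Lambda\boxtimes M_a)$. Each $M_a$ is bounded, so Proposition~\ref{prop:product} allows us to replace $\boxtimes$ by $\otimes$.
\end{proof}

\begin{Prop}\label{prop:ext}
For any decomposition \eqref{eq:decomposition}, the submodule $M_0=1\otimes M_0$ satisfies $\Ext^{*,*}_{\cA}(\Fp,\hM/M_0)=0$.
\end{Prop}
\begin{proof}
Filter each $M_a$ by degree. Since $\hL$ is flat over $k$, it suffices to consider $N=\hL(a)\otimes_kL$ for a finitely generated $k$-module $L$ in degree $0$. We must show that $\Ext_{\cA}(\Fp,N)$ vanishes if $a\notin\Z$, and that $L\to N$ is an $\Ext_{\cA}(\Fp,-)$-isomorphism if $a=0$.

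The exact functor $\Lambda\otimes-$ is left adjoint to the forgetful functor from Steenrod modules to $\cA$-modules. So Proposition~\ref{prop:product} gives $\Ext_{\cA}(\Fp,N)\cong\Ext_{\cD\otimes\cA'}(\Lambda,N)$. The latter is the abutment of a spectral sequence with $E_2$-term $\Ext_{\cA'}(\Fp,\Ext_{\cD}(\Lambda,N))$.

The module $\Lambda$ is projective over the matrix algebra $\cD_m$, and $\Lambda=\colim_m\cD\otimes_{\cD_m}\Lambda$. In each internal degree, $\Ext_{\cD}(\Lambda,N)$ is therefore the derived limit of the tower
\[
\Hom_{\cD_m}(\Lambda,N)=\bigoplus_{j\in\Z,\ p^m\mid j+a}y^ju_a\,L[[s_2^{p^m},\dots,s_r^{p^m}]].
\]
Different values of $j$ lie in different internal degrees. If $j+a\ne0$, the tower in that degree is eventually zero. If $j=a=0$, it is the product of the constant tower $L$ and of towers which are eventually zero, one for each non-constant monomial in $s$. Thus $\Ext_{\cD}(\Lambda,N)$ vanishes for $a\notin\Z$, and it equals $L$ in bidegree $(0,0)$ for $a=0$.

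This settles the case $a\notin\Z$. For $a=0$, it shows that the functor $\Lambda\boxtimes-$, followed by the map $\Lambda\boxtimes L\to N$, induces an isomorphism
\[
\Ext_{\cA}(\Fp,L)\to\Ext_{\cD\otimes\cA'}(\Lambda,N).
\]
The map we need is induced in the same way by $\Lambda\otimes-$. By truncating degrees, each class in the source is represented by a Yoneda extension of bounded modules. So the two maps agree, by the last part of Proposition~\ref{prop:product}.
\end{proof}

\section{Spherical lifting for elementary abelian groups}

We now realize the modules $M_0$ by spectra. This yields the functors $\omega_z$ of Theorem~\ref{thm:e} and the first half of Theorem~\ref{thm:d}.

\subsection{Moore rings}

A \emph{Moore ring} is a connective $p$-complete ring spectrum $B$ for which $\bar B=B\otimes\Fp$ is discrete. Then $B\otimes\Z$ is discrete, $\pi_0B$ is $p$-torsion free and $p$-adically complete, and $\pi_0B/p=\bar B$. We call $B$ \emph{regular} if $\bar B$ is regular Noetherian of finite Krull dimension.

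\begin{Lem}\label{lem:moore}
Let $B$ be a regular Moore ring.
\begin{enumerate}
\item If $Y$ is a bounded below $p$-complete $B$-module and $H_*(Y;\Fp)$ is finitely generated over $\bar B$, then $Y$ is perfect.
\item Let $B'$ be a $B$-algebra such that $B'\otimes\Fp$ is discrete and faithfully flat over $\bar B$. Then $B$ lies in the thick subcategory of $\Mod(B)$ generated by the $B'$-modules.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) By regularity, $\bar B\otimes_BY$ is perfect over $\bar B$. We induct on the length of its Tor-amplitude. The lowest homology group of $Y$ is the reduction mod $p$ of its lowest homotopy group. If the length is positive, coning off finitely many generators of that homology group shortens it. If the length is zero, the homology is finitely generated projective. It lifts to a finitely generated projective $B$-module, a shift of which maps to $Y$ by a homology isomorphism. This map is an equivalence, as both sides are bounded below and $p$-complete.

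(b) Let $I$ be the fiber of $B\to B'$, and let $e=\dim\bar B$. Then $\bar B\otimes_BI^{\otimes m}$ is a flat module in homological degree $-m$. So $\Hom_B(I^{\otimes m},\bar B)$ is $(m-e)$-connective. Now $B\simeq\lim_nB\otimes\Sn/p^n$, and each term is a finite extension of modules $\Sigma^i\bar B$ with $i\ge0$. Hence $\Hom_B(I^{\otimes m},B)$ is $(m-e-1)$-connective. For $m=e+2$ the map $I^{\otimes m}\to B$ is therefore null. So $B$ is a retract of its cofiber, which is a finite extension of $B'$-modules.
\end{proof}

\subsection{Completed Tate constructions}

\begin{Conv}\label{conv}
Until the end of Section~\ref{sec:descent}, $G$ is a finite $p$-group and $R$ is a regular Moore ring. The letter $E$ denotes a non-trivial normal elementary abelian subgroup of $G$, and $Q=G/E$. We use Notation~\ref{not:lambda} for $E$.
\end{Conv}

Let $\cF$ be a $G$-invariant family of subgroups of $E$, and let $\cF'$ consist of the $H\le G$ with $H\cap E\in\cF$. For a spectrum $Y$ with $G$-action, put $Y^{\cF}=(\widetilde{E}\cF'\otimes\underline{Y})^E$. This is an exact lax symmetric monoidal functor to spectra with $Q$-action.

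Unless stated otherwise, $\cF$ is the family of proper subgroups of $E$. Then $Y^{\cF}=Y^{\tau E}$ and $\pi_{-*}\Fp^{\cF}=\Lambda$. For central $E$ we also use, once, the family $\cF_+$ of subgroups of $\ker\lambda_1$. In that case $\pi_{-*}\Fp^{\cF_+}=H^*(E;\Fp)[y^{-1}]$, and $\Lambda_\circ$ is to be read as $\Fp[h]$ in this subsection.

\begin{Lem}\label{lem:nil}
Let $B$ be a Moore ring and $D_n=(B\otimes\Sn)^{\cF}$. Then $p$ is nilpotent in $\pi_0D_n$. The kernel of $\pi_0D_n\to\pi_0\bar B^{\cF}$ is a nil ideal, and its image contains a $p$-power of each element of $\bar B\otimes\Lambda_\circ$.
\end{Lem}
\begin{proof}
The ring $\Z^{\cF}$ is obtained from $\Z^{hE}$ by inverting $p$-torsion classes. Since $D_n$ is a finite extension of $\Z^{\cF}$-modules, $p$ is nilpotent in it. As an $\Sn$-module, $\Sn/p$ is a finite extension of shifts of $\Fp$. So $D_n$ lies in the thick subcategory of $D_n$-modules generated by $\bar B^{\cF}$. Consequently, the map $D_n\to\bar B^{\cF}$ detects units and nilpotent elements.

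All elements of $\bar B$ lift to $\pi_0D_n$. The class $y_\lambda^p$ is integral, so a $p$-power of it lifts by Lemma~\ref{lem:lift}. The lift is a unit whenever $y_\lambda$ is inverted. This gives the last claim.
\end{proof}

\begin{Con}\label{con:theta}
Let $B$ be a Moore $R$-algebra and $J\subseteq\bar B\otimes\Lambda_\circ$ a finitely generated ideal. Lift $p$-powers of its generators to $\pi_0D_n$. By Lemma~\ref{lem:nil}, the radical of the resulting ideal is independent of all choices. So derived $J$-completion of $D_n$-modules is defined. It is a localization compatible with tensor products, and it commutes with restriction along $D_{n+1}\to D_n$. For $X\in\rep(G,R)$, put
\[
\Theta_{B,J}(X)=\lim_n\big((X\otimes_RB\otimes\Sn)^{\cF}\big)^\wedge_J.
\]
This is an exact lax symmetric monoidal functor to $B$-modules with $Q$-action. It is natural for inclusions of families, and for maps $(B,J)\to(B_1,J_1)$ carrying $J$ into $\sqrt{J_1}$. The same definition applies if $Q$ acts on the $R$-algebra $B$ and $J$ is invariant. The $Q$-action on $\Theta_{B,J}(X)$ is then semilinear.

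The category of bounded $B$-modules is the colimit over $n$ of the categories of bounded $B\otimes\Sn$-modules. Indeed, restriction is an equivalence on objects whose homotopy lies in a given interval of length at most $n$. We thus obtain, for fixed $X$, an exact functor on all bounded spectra $Z$,
\[
\theta(Z)=\big((X\otimes_RB\otimes Z)^{\cF}\big)^\wedge_J,\qquad\text{with}\quad\Theta_{B,J}(X)=\lim_n\theta(\Sn).
\]
\end{Con}

\begin{Rem}\label{rem:reduce}
We will use two reductions repeatedly. First, the values of $\theta$ are $p$-complete, and $\Sn/p\in\Thick\langle\Fp\rangle$. So a natural map between such constructions is an equivalence as soon as it is one for $Z=\Fp$.

Second, the restriction of $X\otimes\Fp$ to $E$ lies in the thick subcategory generated by the trivial representation $\bar R$. To see this, filter its homology by the powers of the augmentation ideal of $\bar R[E]$, which is nilpotent, and use that $\bar R$ is regular.
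\end{Rem}

\subsection{Finiteness}

Let $\bA=\End_{\Sp}(\Fp)$, so that $\pi_{-*}\bA=\cA$. Let $\rho=\Hom_{\bA}(\Fp,-)$ be the right adjoint of $\Fp\otimes-\colon\Sp\to\Mod(\bA)$. Any exact functor $F\colon\Thick\langle\Fp\rangle\to\Sp$ satisfies $F(Z)\simeq\Hom_{\bA}(\Hom(Z,\Fp),F(\Fp))$. Since $\colim_n\Hom(\Sn/p^n,\Fp)\simeq\Fp$, we get
\begin{equation}\label{eq:rho}
\lim_nF(\Sn/p^n)\simeq\rho F(\Fp).
\end{equation}
In particular, $\Theta_{B,J}(X)\simeq\rho\,\theta(\Fp)$, and $\rho(\Fp\otimes Y)\simeq Y^\wedge_p$ for bounded below $Y$.

\begin{Lem}\label{lem:adams}
Let $N$ be an $\bA$-module, and let $L\subseteq\pi_*N$ be a bounded $\cA$-submodule with $\Ext_{\cA}(\Fp,\pi_*N/L)=0$. Then $\rho N$ is bounded below and $p$-complete, and the counit maps $H_*(\rho N;\Fp)$ isomorphically onto $L$.
\end{Lem}
\begin{proof}
A free resolution of $\Fp$ gives a conditionally convergent spectral sequence
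\[
\Ext_{\cA}^{s,t}(\Fp,L)\cong\Ext_{\cA}^{s,t}(\Fp,\pi_*N)\Longrightarrow\pi_{t-s}\rho N.
\]
We induct on the number of non-zero degrees of $L$. If $L=0$, then $\rho N=0$.

Otherwise, let $i$ be the lowest homological degree of $L$. Then $\cA$ acts trivially on $L_i$, and the $E_2$-term vanishes for $t-s<i$. So there are no obstructions to lifting elements of $L_i$ to $\pi_i\rho N$. Lifting a basis gives a sum $Y$ of $i$-spheres and a map $\Fp\otimes Y\to N$ which is an isomorphism onto $L_i$ on homotopy. Its cofiber $N'$ satisfies the hypothesis with the submodule $L/L_i\subseteq\pi_*N/L_i=\pi_*N'$.

Applying $\rho$ gives a cofiber sequence $Y^\wedge_p\to\rho N\to\rho N'$. Its homology sequence is short exact, because $H_*Y$ injects into $\pi_*N$. The claim for $N$ thus follows from the claim for $N'$.
\end{proof}

Now let $B$ be a regular Moore $R$-algebra and $z\in\Omega(\bar B)$. Define
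\[
\omega_z=\Theta_{B,(h_2-z_2,\dots,h_r-z_r)},\qquad M(X)=\pi_{-*}(X\otimes_RB\otimes\Fp)^{\tau E}.
\]
By Remark~\ref{rem:reduce}, $M(X)$ is finitely generated over the Noetherian ring $\bar B\otimes\Lambda$. It is a Steenrod module by functoriality in $\Fp$. So Proposition~\ref{prop:structure} applies to it, with $k=\bar B$.

\begin{Thm}\label{thm:points}
Let $X\in\rep(G,R)$.
\begin{enumerate}
\item The $B$-module $\omega_z(X)$ is perfect. For any decomposition \eqref{eq:decomposition} of $\widehat{M(X)}$, the natural map $H_*(\omega_z(X);\Fp)\to\widehat{M(X)}$ is an isomorphism onto $M_0$.
\item The unit $B\to\omega_z(R)$ is an equivalence.
\item Let $B\to B_1$ be a map of regular Moore $R$-algebras with $\bar B\to\bar B_1$ flat, and let $z'$ be the image of $z$. Then $\omega_z(X)\otimes_BB_1\to\omega_{z'}(X)$ is an equivalence.
\end{enumerate}
\end{Thm}
\begin{proof}
By finite generation, the homotopy of $\theta(\Fp)$ is $\widehat{M(X)}$. Each Steenrod operation acts $\pi_0D_n$-linearly for large $n$, so it acts by the continuous extension of its action on $M(X)$. Part (a) now follows from \eqref{eq:rho}, Proposition~\ref{prop:ext}, Lemma~\ref{lem:adams}, and Lemma~\ref{lem:moore}(a).

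The maps in (b) and (c) are maps of perfect modules over a Moore ring, so we may check them on homology. For (b), we have $M_0=\bar B$. For (c), flatness shows that the Steenrod module over $B_1$ is $M(X)\otimes_{\bar B}\bar B_1$. Its completion inherits a decomposition \eqref{eq:decomposition} with the modules $M_a\otimes_{\bar B}\bar B_1$, and we apply (a).
\end{proof}

\subsection{A central subgroup of order \texorpdfstring{$p$}{p}}

For each $E$, define a commutative algebra in $\Rep(G,R)$ by
\[
A_E(X)=\Theta_{R,0}(X)^{hQ}=\lim_n\big((X\otimes\Sn)^{\tau E}\big)^{hQ}.
\]
Suppose that $E=C$ is central of order $p$. Then $\Omega$ is a point. The maps $X\to X\otimes\Sn$ are increasingly connected, so both homotopy orbits and homotopy fixed points commute with the limit over $n$. Thus, for $B=R$, we have $\omega_z(X)=X^{tC}$ and $A_C(X)=(X^{tC})^{hG/C}$.

\begin{Con}
Let $V_0$ be the real representation of $C$ with mod $p$ Euler class $y$, and put $V=\Ind_C^GV_0$ and $q=[G:C]$. Then $V|_C\cong qV_0$. The homotopy groups of $BGL_1\bS$ are finite, so $[BG,BGL_1\bS]$ is an abelian pro-$p$-group. For $a\in q\Z_p$ we may therefore form the invertible object
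\[
S_a=R\otimes\big(S^{\dim V-V}\big)^{\otimes a/q}\in\rep(G,R).
\]
We have $S_a\otimes S_b\simeq S_{a+b}$ and $M(S_a)\cong\bar R\otimes\Lambda(a)$. For integral $a$, the latter is the Thom isomorphism. The general case follows because the value of any one Steenrod operation on the Thom class is locally constant in $a$. Since $\Z+q\Z_p=\Z_p$, we can and do choose $\Xi\subseteq q\Z_p$.
\end{Con}

\begin{Prop}\label{prop:blocks}
Let $j^*=A_C\otimes\infl(-)\colon\Rep(G/C,R)\to\Mod_{\Rep(G,R)}(A_C)$. Then
\[
\prod_{a\in\Xi}\Rep(G/C,R)\to\Mod_{\Rep(G,R)}(A_C),\qquad(Y_a)\mapsto\bigoplus_aS_a\otimes j^*Y_a,
\]
is an equivalence. Moreover, $j^*\epsilon_{G/C}\simeq\epsilon_G\otimes A_C$.
\end{Prop}
\begin{proof}
For $Y,Y'\in\rep(G/C,R)$ we have
\[
\Hom_{A_C}(S_a\otimes j^*Y,S_b\otimes j^*Y')\simeq\big(S_{b-a}^{tC}\otimes_RY^\vee\otimes_RY'\big)^{hG/C}.
\]
By Theorem~\ref{thm:points}, the unit $R\to R^{tC}$ is an equivalence, and $S_{b-a}^{tC}=0$ for distinct $a,b\in\Xi$. The functor preserves colimits and compact objects, so it is fully faithful.

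It remains to see that its image contains the generators $A_C\otimes X$, for $X\in\rep(G,R)$. Choose a decomposition \eqref{eq:decomposition} of $M(X)$; here completion has no effect. Put $Y_a=(S_{-a}\otimes X)^{tC}$. The module $M(S_{-a}\otimes X)=\Lambda(-a)\otimes_\Lambda M(X)$ inherits a decomposition indexed by $\Xi-a$. So Theorem~\ref{thm:points} shows that $Y_a\in\rep(G/C,R)$ and $H_*(Y_a;\Fp)\cong M_a$. In particular, almost all $Y_a$ vanish.

The object $Y_a$ represents $j_*(S_{-a}\otimes A_C\otimes X)$. Evaluated at $X'\in\rep(G,R)$, the counit $\bigoplus_aS_a\otimes j^*Y_a\to A_C\otimes X$ is obtained by applying $(-)^{hG/C}$ to the multiplication map
\[
\bigoplus_a(X'\otimes S_a)^{tC}\otimes_RY_a\to(X'\otimes X)^{tC}.
\]
This map makes sense for any $R$-module $X'$ with $C$-action. For perfect $X'$, it is the limit of its values on the $X'\otimes\Sn$. By Remark~\ref{rem:reduce} we may thus take $X'=\bar R$. On homotopy groups, the map is then the isomorphism \eqref{eq:decomposition}.

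Finally, the fiber of $\infl\epsilon_{G/C}\to\epsilon_G$ is built from orbits $G/H$ with $C\not\le H$. The group $C$ acts freely on these, so they are killed by $A_C$.
\end{proof}

\begin{Rem}\label{rem:cp}
For $G=C_p$, Proposition~\ref{prop:blocks} and Lemma~\ref{lem:strata}(d) give $\StMod(C_p,\bS)\simeq\prod_{\Z_p/\Z}\Mod(\bS^\wedge_p)$. The permutation modules generate only the factor indexed by $0$.
\end{Rem}

\section{Descent along a central subgroup}\label{sec:descent}

Convention~\ref{conv} remains in force. Our aim is the following theorem.

\begin{Thm}\label{thm:descent}
The category $\Rep^\Phi(G,R)$ is minimal over $R$. For every central subgroup $C\le G$ of order $p$, we have $\epsilon_G\in\Loco{A_C}$.
\end{Thm}

We first build $\epsilon_G$ from all the algebras $A_E$. Next we discard the non-central $E$. Finally we compare a central $E$ with its subgroups of order $p$.

\subsection{Reduction to central elementary abelian subgroups}

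\begin{Lem}\label{lem:normal}
If $G\ne1$, then $\epsilon_G$ lies in the thick tensor ideal generated by the $A_E$, where $E$ runs through the non-trivial normal elementary abelian subgroups.
\end{Lem}
\begin{proof}
Isotropy separation gives a finite filtration of the $G$-sphere with one quotient $g_H$ for each conjugacy class of subgroups. Here $g_H$ is induced from $N_G(H)$, and $(g_H\otimes Z)^G$ is the spectrum of $N_G(H)/H$-homotopy orbits of the geometric $H$-fixed points of $Z$. Since $\unit\simeq\lim_nb(R\otimes\Sn)$, the unit of $\Rep(G,R)$ has a finite filtration with quotients $F_H=\lim_n(g_H\otimes b(R\otimes\Sn))$. By \eqref{eq:borel},
\[
F_H(X)=\lim_n\big((X\otimes\Sn)^{\tau H}\big)_{hN_G(H)/H}.
\]
There are four cases.
\begin{itemize}
\item If $H=1$, then $F_H(X)=X_{hG}$. So $F_H=EG_+$, which is killed by $\epsilon_G$.
\item If $H$ is not elementary abelian, then $\Z^{\tau H}=0$. This follows from Carlson's theorem \cite{Car00} that $\Z$ is a summand of a finite extension of modules induced from elementary abelian subgroups. Hence $(-)^{\tau H}$ kills bounded spectra, and $F_H=0$.
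\item If $H$ is not normal, then $F_H$ is induced from a proper subgroup, because induction preserves limits. So it is killed by $\epsilon_G$.
\item If $H=E$ is non-trivial, normal, and elementary abelian, then $F_E$ is an $A_E$-module, since $(-)_{hQ}$ is a module over the lax monoidal functor $(-)^{hQ}$.
\end{itemize}
Tensoring the filtration with $\epsilon_G$ proves the lemma.
\end{proof}

The next lemma recovers $A_E$ from a completion along the graph of a family of functions on $\Omega$.

\begin{Lem}\label{lem:frobenius}
Let $I$ be a finite $Q$-set and $i\mapsto f_i$ an equivariant map $I\to\Lambda_\circ$. Let $B=R[t_i\mid i\in I]^\wedge_p$, with $Q$ permuting the variables, and let $J=(t_i-f_i)_{i\in I}$. Then $A_E\in\Thickt{\Theta_{B,J}^{hQ}}$.
\end{Lem}
\begin{proof}
Polynomial rings are understood as monoid algebras. Put $B_m=R[t_i^{p^m}]^\wedge_p$ and $J_m=(t_i^{p^m}-f_i^{p^m})$. We claim that
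\[
\Theta_{R,0}\to\lim_m\Theta_{B_m,J_m}
\]
is an equivalence. By Remark~\ref{rem:reduce}, we may check this for $Z=\Fp$. Let $M=\pi_*(X\otimes\Fp)^{\tau E}$ and $s_i=t_i-f_i$. The homotopy of the $m$-th term is $M[s_i^{p^m}]$ before completion, and $M[[s_i^{p^m}]]$ after it. As in the proof of Proposition~\ref{prop:ext}, this tower has limit $M$ and vanishing $\lim^1$. The claim follows.

The map $B_m\to B$ has a $Q$-equivariant $B_m$-linear retraction, which kills the monomials outside $B_m$. Over $\bar B$, the ideals $J_m$ and $J$ have the same radical. So $\Theta_{B_m,J_m}$ is a $Q$-equivariant retract of $\Theta_{B,J}$. Hence $A_E$ is the fiber of an endomorphism of a retract of $\prod_m\Theta_{B,J}^{hQ}$. This product is a module over the algebra $\Theta_{B,J}^{hQ}$.
\end{proof}

\begin{Lem}\label{lem:noncentral}
If $E$ is not central, then $\epsilon_G\otimes A_E=0$.
\end{Lem}
\begin{proof}
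The non-trivial $p$-group $W=G/C_G(E)$ acts freely on $\Omega$. Indeed, a geometric point of $\Omega$ is an additive embedding $\phi$ of $\Hom(E,\Fp)$ into a field of characteristic $p$, taken up to scalars. If $\phi\circ w=c\phi$, then $c$ has $p$-power order, so $c=1$ and $w=1$. Thus $\Lambda_\circ$ is a Galois extension of $\Lambda_\circ^W$, and some $f\in\Lambda_\circ$ satisfies $\sum_{w\in W}wf=1$.

Apply Lemma~\ref{lem:frobenius} with $I=W$ and $f_w=wf$, and put $A'=\Theta_{B,J}^{hQ}$. Let $\sigma\in\pi_0B^{hQ}$ be the transfer of the variable $t_1$ from its stabilizer $C_G(E)/E$. Its underlying element $\sum_wt_w$ is congruent to $1$ modulo $J$. So $\sigma$ becomes a unit in every $(D_n)^\wedge_J$, and hence in $A'(R)$.

On the other hand, being a transfer, the map $\sigma\colon\unit\to A'$ factors through $A'\otimes G/C_G(E)_+$. So it vanishes after tensoring with $\epsilon_G$. It follows that $\epsilon_G\otimes A'=0$, and Lemma~\ref{lem:frobenius} gives the result.
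\end{proof}

\subsection{Moving the universal point to the boundary}

\begin{Prop}\label{prop:boundary}
Let $E$ be central, and let $C\le E$ have order $p$. There is a commutative algebra $A_{C,E}$ in $\Rep(G,R)$ with the following properties:
\begin{enumerate}
\item It receives algebra maps from both $A_E$ and $A_C$.
\item $A_E\in\Thickt{A_{C,E}}$. In particular, $A_E\in\Thickt{A_C}$.
\item The $R$-module $R^{\tau Q}$ lies in $\Loc\langle(\epsilon_G\otimes A_{C,E})(R)\rangle$.
\end{enumerate}
\end{Prop}
\begin{proof}
Choose the basis so that $\lambda_2,\dots,\lambda_r$ vanish on $C$. Write $t=(t_2,\dots,t_r)$, and lift $\delta=\delta(t)$ to an integral polynomial. Consider the following rings with trivial $Q$-action:
\begin{align*}
B&=R[t][\delta^{-1}]^\wedge_p, & \bar B&=\bar R[t][\delta^{-1}],\\
B_+&=R[t]^\wedge_{(p,t)}, & \bar B_+&=\bar R[[t]],\\
B_\infty&=B_+[\delta^{-1}]^\wedge_p, & \bar B_\infty&=\bar R[[t]][\delta^{-1}],\\
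B_\Delta&=(B\otimes_RB)^\wedge_{(p,\,t'-t)}, & \bar B_\Delta&=\bar B[[t'-t]].
\end{align*}
Here $t'$ denotes the coordinates of the second factor. Completion preserves connectivity. On connective objects it commutes with $-\otimes\Fp$, since $\Fp$ has finite skeleta. This justifies the right hand column, so all four rings are regular Moore rings. The map $\bar B\to\bar B_\infty$ and both maps $\bar B\to\bar B_\Delta$ are flat. Over each of the four rings, let $J=(h-t)$. Define
\[
A_{C,E}=\Theta_{B_\infty,J}^{hQ}.
\]

(a) The map from $A_E$ is given by naturality. For the map from $A_C$ we use the family $\cF_+$. Its only member contained in $C$ is the trivial group. So the passage from genuine to homotopy $E/C$-fixed points gives a $Q$-equivariant lax monoidal transformation
\begin{equation}\label{eq:boundary}
Y^{\cF_+}\to(Y^{tC})^{hE/C}.
\end{equation}
We claim that it is a $J$-completion for $Y=X\otimes_RB_+\otimes\Sn$. By Remark~\ref{rem:reduce} we may take $Y=\bar B_+$. Since $E=C\times\ker\lambda_1$, the map \eqref{eq:boundary} is then, in each degree, a finite sum of copies of
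\[
\bar R[[t]][h]\to\bar R[[t]][[h]]=\bar R[[t]][[h-t]].
\]
This is the completion at $(h-t)$, which proves the claim. We obtain $Q$-equivariant lax symmetric monoidal transformations
\[
(X^{tC})^{hE/C}\to\lim_n\big((X\otimes_RB_+\otimes\Sn)^{tC}\big)^{hE/C}\xleftarrow{\ \sim\ }\Theta^{\cF_+}_{B_+,J}(X)\to\Theta_{B_\infty,J}(X).
\]
Taking $Q$-homotopy fixed points gives the algebra map $A_C\to A_{C,E}$.

(b) Let $\omega=\omega_t$ be the functor attached to the universal point $t\in\Omega(\bar B)$. For a $B$-module $N$, define $F_N\in\Rep(G,R)$ by
\[
F_N(X)=(\omega(X)\otimes_BN)^{hQ}.
\]
The functor $N\mapsto F_N$ is exact and lax symmetric monoidal. Theorem~\ref{thm:points}(c) gives $F_{B_\infty}\simeq A_{C,E}$. Since $\delta(t)$ is invertible modulo $J$, Remark~\ref{rem:reduce} shows that $\Theta_{R[t]^\wedge_p,J}\simeq\omega$. So Lemma~\ref{lem:frobenius}, applied to the functions $h_i$, gives $A_E\in\Thickt{F_B}$.

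We now compare the two points $t,t'\in\Omega(\bar B_\Delta)$. Put $J'=(h-t')$. Both maps
\[
\Theta_{B_\Delta,J}\to\Theta_{B_\Delta,J+J'}\leftarrow\Theta_{B_\Delta,J'}
\]
are equivalences. Indeed, for $Z=\Fp$, each homotopy group on the left is finitely generated over $\bar B[[t'-t,h-t]]$, so it is already complete at $J+J'$. The right hand map is symmetric. By Theorem~\ref{thm:points}(c), the two base changes of $\omega(X)$ to $B_\Delta$ are therefore equivalent. The equivalence is $B_\Delta$-linear, $Q$-equivariant, and natural in $X$.

Form $B'=B_\Delta\otimes_BB_\infty$ using the \emph{second} map $B\to B_\Delta$, and regard it as a $B$-algebra using the \emph{first}. Let $N$ be a $B'$-module. By the previous paragraph, $F_N$ does not change if we let $B$ act on $N$ through the second map instead of the first. That action extends to $B_\infty$. Hence $F_N$ is a module over $A_{C,E}$.

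By Lemma~\ref{lem:moore}(b), it remains to show that $\bar B'=\bar B_\Delta\otimes_{\bar B}\bar B_\infty$ is faithfully flat over $\bar B$. It is flat over $\bar B_\Delta$, and so over $\bar B$. Let $\bar B\to\kappa$ be a map to a field, with $t\mapsto z$. Then $\kappa\otimes_{\bar B}\bar B'$ admits a ring map to
\[
\kappa[[t'-z]]\otimes_{\kappa[t'][\delta^{-1}]}\kappa[[t']][\delta^{-1}].
\]
This ring is non-zero, because both factors are domains containing $\kappa[t'][\delta^{-1}]$. So all fibers of $\bar B\to\bar B'$ are non-empty.

(c) For a finite $G$-spectrum $Z$, let $Z^{\Phi E}$ be its geometric $E$-fixed points, a finite $Q$-spectrum. We have $(Z\otimes Y)^{\tau E}\simeq Z^{\Phi E}\otimes Y^{\tau E}$. So Theorem~\ref{thm:points}(b) gives a natural equivalence
\[
A_{C,E}(R\otimes Z)\simeq(Z^{\Phi E}\otimes B_\infty)^{hQ}.
\]
Write $\epsilon_G$ as a filtered colimit of finite $G$-spectra. Since $\epsilon_G^{\Phi E}=\epsilon_Q$, we find $(\epsilon_G\otimes A_{C,E})(R)\simeq B_\infty^{\tau Q}$.

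The map $\bar R\to\bar B_\infty$ is faithfully flat. By Lemma~\ref{lem:moore}(b), the module $R^{\tau Q}$ lies in the thick subcategory generated by the $N^{\tau Q}$, for $B_\infty$-modules $N$. Each $N^{\tau Q}$ is a $B_\infty^{\tau Q}$-module, so it lies in $\Loc\langle B_\infty^{\tau Q}\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We induct on $|G|$. For $G=1$ we have $\Rep^\Phi(G,R)=\Mod(R)$, and there is nothing to prove.

Let $G\ne1$. For a central subgroup $C$ of order $p$, let $\cT_C$ be the category of $\epsilon_G\otimes A_C$-modules in $\Rep(G,R)$. Proposition~\ref{prop:blocks} identifies $\cT_C$ with $\prod_{\Xi}\Rep^\Phi(G/C,R)$. By induction and Proposition~\ref{prop:permanence}(b), the category $\cT_C$ is minimal over $R$.

Let $C'\ne C$ be another central subgroup of order $p$, and put $E=CC'$. By Proposition~\ref{prop:boundary}(a), $\epsilon_G\otimes A_{C',E}$ is an object of $\cT_{C'}$. By Proposition~\ref{prop:minimal}, it generates a localizing ideal of the form $\widetilde{\cZ}$. Then $\cZ$ contains $(\epsilon_G\otimes A_{C',E})(R)$, and so it contains $R^{\tau Q}$ by Proposition~\ref{prop:boundary}(c). By the inductive hypothesis for $Q$, the module $R$ is a retract of $R^{\tau Q}$. Hence $\widetilde{\cZ}=\cT_{C'}$. Forgetting module structures and using Proposition~\ref{prop:boundary}(a) and (b), we obtain
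\[
\epsilon_G\otimes A_{C'}\in\Loco{A_{C',E}}\subseteq\Loco{A_E}\subseteq\Loco{A_C}.
\]

By Proposition~\ref{prop:boundary}(b) again, it follows that $\epsilon_G\otimes A_E\in\Loco{A_C}$ for every central $E$. Lemmas~\ref{lem:normal} and~\ref{lem:noncentral} now give $\epsilon_G\in\Loco{A_C}$. Finally, apply Proposition~\ref{prop:permanence}(a) to the base change functor $\Rep^\Phi(G,R)\to\cT_C$.
\end{proof}

\section{Stratification and its consequences}

We assemble the strata to prove Theorem~\ref{thm:b}. We then deduce Theorem~\ref{thm:c} and specialize to the sphere. From now on, $G$ is again an arbitrary finite group.

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
For $p$ dividing $|G|$, the completion $R^\wedge_p$ is a regular Moore ring. By Lemma~\ref{lem:strata}(d) and Theorem~\ref{thm:descent}, each $\Rep^\Phi(P,R)$ is minimal over $R_P$. By Lemma~\ref{lem:strata}(a) and (c), the functor
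\[
(\varphi_P^*)\colon\Rep(G,R)\to\prod_{(P)}\Rep^\Phi(P,R)
\]
satisfies the hypothesis of Lemma~\ref{lem:detect}.

Conjugation by $N_G(P)$ acts on $\Rep^\Phi(P,R)$ by equivalences under $\Mod(R_P)$, so it fixes the objects $\iota^*Z$ and $\iota^!Z$. By Lemma~\ref{lem:strata}(b), the object $\varphi_P^*\varphi_{P*}\iota^*Z$ is a non-empty finite sum of copies of $\iota^*Z$, and the other components of $\varphi_{P*}\iota^*Z$ vanish.

Given $Y\in\Rep(G,R)$, choose $Z_P\in\Mod(R_P)$ with $\varphi_P^*Y\sim\iota^*Z_P$. Then $\Supp_P(Y)=\Loc\langle Z_P\rangle$ by Proposition~\ref{prop:minimal}, and Lemma~\ref{lem:detect} gives
\begin{equation}\label{eq:normalform}
Y\sim\bigoplus_{(P)}\varphi_{P*}\iota^*Z_P.
\end{equation}
So a localizing ideal $\cL$ is determined by the localizing subcategories $\{Z\mid\varphi_{P*}\iota^*Z\in\cL\}$. Conversely, given a family $(\cZ_P)$, consider the localizing ideal
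\[
\{\,Y\mid\varphi_P^*Y\in\widetilde{\cZ}_P\text{ for all }P\,\}=\{\,Y\mid\Supp_P(Y)\subseteq\cZ_P\text{ for all }P\,\}.
\]
It contains $\varphi_{P*}\iota^*Z$ exactly when $Z\in\cZ_P$. This proves the first bijection. The same argument, with $\varphi_P^!$, $\iota^!$, and $\approx$ in place of $\varphi_P^*$, $\iota^*$, and $\sim$, proves the second.

The category $\StMod(G,R)$ is the full subcategory of $\Rep(G,R)$ on the objects which restrict to zero on the trivial group. It is both a localizing ideal and a colocalizing coideal. Its ideals and coideals thus correspond to the families with $\cZ_1=0$.
\end{proof}

\begin{Cor}[Tensor product formula]
Let $R$ be as in Theorem~\ref{thm:b}. For $Y,Y'\in\Rep(G,R)$ we have
\[
\Supp_P(Y\otimes Y')=\Loc\langle\,Z\otimes_{R_P}Z'\mid Z\in\Supp_P(Y),\ Z'\in\Supp_P(Y')\,\rangle.
\]
\end{Cor}
\begin{proof}
If $\varphi_P^*Y\sim\iota^*Z$ and $\varphi_P^*Y'\sim\iota^*Z'$, then $\varphi_P^*(Y\otimes Y')\sim\iota^*(Z\otimes_{R_P}Z')$.
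\end{proof}

\subsection{Comparison with permutation modules}

\begin{proof}[Proof of Theorem~\ref{thm:c}]
Let $i^*$ be the inclusion of $\Perm(G,R)$. Every $Y\in\Rep(G,R)$ satisfies $Y\sim i^*Y_0$ for some $Y_0$. In the setting of Theorem~\ref{thm:b}, this follows from \eqref{eq:normalform}, since $\varphi_{P*}\iota^*Z$ is built from $\ind_P^G\epsilon_P$. In the setting of Theorem~\ref{thm:a}, every closed subset of the spectrum is the support of an object of $\Thick\langle\unit\rangle$. So the idempotents attached to points come from $\Perm(G,R)$, and they generate all localizing ideals by stratification.

By the projection formula, $i_*$ maps the localizing ideal generated by $i^*\cL$ into $\cL$, for every localizing ideal $\cL$ of $\Perm(G,R)$. Since $i_*i^*\simeq\id$, we get the bijection on localizing ideals.

Now let $e\to\unit\to f$ be the idempotent triangle of a smashing ideal of $\Rep(G,R)$. Choose $Y_1,Y_2$ with $e\sim i^*Y_1$ and $f\sim i^*Y_2$. Then $Y_1\otimes Y_2=0$, while $i_*e\in\Loco{Y_1}$ and $i_*f\in\Loco{Y_2}$. So $i_*e\to\unit\to i_*f$ is an idempotent triangle. Its image under $i^*$ is the original triangle, because $i^*i_*e\otimes f=0$ and $e\otimes i^*i_*f=0$. Conversely, $i^*$ preserves idempotent triangles.
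\end{proof}

\subsection{The sphere}

Every module $Z$ over $\bS_{(p)}$ or over $\bS^\wedge_p$ generates the same localizing subcategory as $Z/p\oplus Z[1/p]$. The two rings have the same $p$-power torsion modules, and both become fields after inverting $p$. So their module categories have the same localizing subcategories. Part (b) of the theorem in the introduction is therefore the case $R=\bS$ of Theorem~\ref{thm:b}. After chromatic localization, the answer becomes finite.

\begin{Cor}
Let $G$ be a $p$-group, and let $L_n$ denote $E(n)$-localization at $p$. The localizing tensor ideals of the category of $L_n\bS$-modules in $\StMod(G,\bS)$ correspond bijectively to the subsets of
\[
\{\text{conjugacy classes of non-trivial subgroups of }G\}\times\{0,1,\dots,n\}.
\]
\end{Cor}
\begin{proof}
These are the ideals of $\StMod(G,\bS)$ contained in $\Loco{L_n\bS}$. They correspond to the families in which each $\cZ_P$ consists of $E(n)$-local spectra. By \cite[Thm.~6.14]{HS}, the localizing subcategories of $E(n)$-local spectra correspond to the subsets of $\{0,\dots,n\}$.
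\end{proof}

Over $\Z$, the telescope conjecture holds in the stable module category \cite{Bar21}. This does not persist over the sphere.

\begin{Cor}
If $G\ne1$, then $\StMod(G,\bS)$ has a smashing ideal which is not generated by compact objects.
\end{Cor}
\begin{proof}
Let $C\le G$ have prime order $p$. By Theorem~\ref{thm:points}, the support at $C$ of a compactly generated ideal is generated by perfect $\bS^\wedge_p$-modules. The smashing ideal $\ker(L_2\bS\otimes-)$ has as its support at $C$ the category of $E(2)$-acyclic $p$-local spectra. By \cite{BHLS}, this category is not generated by finite spectra.
\end{proof}

\begin{Rem}
Theorem~\ref{thm:b} is a classification relative to $\Mod(R_P)$. It shows that an absolute answer for $\StMod(G,\bS)$, for any one $G\ne1$, would include a classification of the localizing subcategories of $\Sp_{(p)}$.

We do not know whether Theorem~\ref{thm:c} holds for every connective ring spectrum with Noetherian $\pi_0$. Our argument does not cover Moore rings with singular reduction, for which the second reduction in Remark~\ref{rem:reduce} fails. Nor does it cover rings such as $MU$, whose homotopy and homology are both unbounded.
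\end{Rem}

\end{document}
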